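# Soliton resolution and partial regularity of the blow-up surface for the subconformal wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an arbitrary blow-up solution of $u_{tt}=\Delta u+|u|^{p-1}u$ in $\mathbb R^N$, with $N\ge2$ and $1<p<\frac{N+3}{N-1}$. We assume no symmetry, sign or smallness. At every point of the blow-up surface, characteristic or not, the solution resolves into a finite nonempty sum of decoupled, Lorentz-boosted self-similar solutions. Outside a closed set of Hausdorff dimension at most $N-1$, the surface is $C^1$ and spacelike and the blow-up is of ODE type. The bound $N-1$ is optimal. The starting point is the asymptotic decomposition of Li and Zhao for damped Klein–Gordon equations, which we transfer to hyperbolic space.

## 1. Introduction

Let $N\ge 2$, $1<p<\frac{N+3}{N-1}$ and $f(u)=|u|^{p-1}u$. Let $u$ be a real solution of
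$$u_{tt}=\Delta u+f(u),\qquad (u,u_t)|_{t=0}\in H^1\times L^2(\mathbb R^N),\tag{1.1}$$
which is not global. Its maximal influence domain is $D=\{(t,x):0\le t<T(x)\}$, where $T$ is positive and 1-Lipschitz [1]. The graph $\Gamma$ of $T$ is the *blow-up surface*.

A point $x$ is *non-characteristic* if, for some $\delta<1$, we have $T(x')\ge T(x)-\delta|x'-x|$ for all $x'$ near $x$. Let $\mathcal R$ be the set of these points. Its complement $\mathcal S$ is the set of *characteristic* points.

Put
$$a=\frac2{p-1},\qquad \alpha=a-\frac{N-1}2>0,\qquad \rho(y)=(1-|y|^2)^\alpha,\qquad \mathbb B=\{|y|<1\}.$$
In similarity variables, $w_x(s,y)=e^{-as}u(T(x)-e^{-s},x+e^{-s}y)$ solves
$$w_{ss}+2y\cdot\nabla w_s+(2a+1)w_s=\rho^{-1}\operatorname{div}\big(\rho\nabla w-\rho(y\cdot\nabla w)y\big)-a(a+1)w+f(w)\tag{1.2}$$
on $\mathbb B$. The energy norm and the Lyapunov functional are
$$\|(w,w_s)\|_{\mathcal H}^2=\int_{\mathbb B}\big(w_s^2+|\nabla w|^2-(y\cdot\nabla w)^2+a(a+1)w^2\big)\rho,$$
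$$E=\frac12\|(w,w_s)\|_{\mathcal H}^2-\frac1{p+1}\int_{\mathbb B}|w|^{p+1}\rho .$$
The *ODE profiles* are the stationary solutions $\pm\kappa(d)$, where
$$\kappa(d,y)=\kappa_0\frac{(1-|d|^2)^{a/2}}{(1+d\cdot y)^a},\qquad |d|<1,\qquad \kappa_0^{p-1}=a(a+1).$$
They all have the same energy $E_0$. Let $\mathcal R_0$ be the set of $x\in\mathcal R$ for which $(w_x,\partial_sw_x)(s)$ converges in $\mathcal H$ to some $(\pm\kappa(d),0)$. Put $\Sigma=\mathbb R^N\setminus\mathcal R_0$, so that $\mathcal S\subset\Sigma$.

### Previous results

For $N=1$ the theory is complete, by work of Merle and Zaag [11, 12]. There $\mathcal R=\mathcal R_0$, the function $T$ is $C^1$ on $\mathcal R$, and $\mathcal S$ is discrete. At each point of $\mathcal S$ the solution resolves into a sum of ODE profiles. These results extend to radial solutions away from the origin [13].

For $N\ge2$ without symmetry, the best results known to me are the following. Zaag's 2026 survey [19] gives an overview.

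- The blow-up rate is known at non-characteristic points [9, 10]. At characteristic points there are weaker upper bounds and no lower bound. The possibility that $w_x\to0$ is left open in [15].
- The set $\mathcal R_0$ is open, and $T$ is $C^1$ on it [14, 15]. Merle and Zaag remark in [14] that they do not know whether $\mathcal R_0$ is always nonempty. They also list the structure of $\mathcal S$ in higher dimensions as an open problem.
- The surface is regular under positivity and monotonicity conditions on the data (Caffarelli–Friedman [4]), and for regular perturbations of ODE-type blow-up (Kadar–Li [7]).
- There is a planar example with four solitons at one point [16].

### New results

Let $g(Z,Z')=-tt'+x\cdot x'$ be the Minkowski product. Let
$$\mathbb H=\{\xi=(\xi^0,\xi'):g(\xi,\xi)=-1,\ \xi^0>0\}$$
be hyperbolic space, with origin $o=(1,0)$. The group $G=SO^+(1,N)$ acts on it by isometries. Identify $\mathbb H$ with $\mathbb B$ by $y=-\xi'/\xi^0$, and set
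$$z=1/\xi^0=\sqrt{1-|y|^2},\qquad v_x=z^aw_x,\qquad m=a(a+1-N)=\alpha^2-\tfrac{(N-1)^2}4 .$$
As shown in Section 2, $\|(w,0)\|_{\mathcal H}$ is equivalent to $\|v\|_{H^1(\mathbb H)}$. Let $\mathcal Q$ be the set of nonzero $H^1(\mathbb H)$ solutions of
$$-\Delta_{\mathbb H}Q+mQ=f(Q).\tag{1.3}$$
These are finite-energy stationary solutions of (1.2). Write $I(Q)$ for their energy.

**Theorem 1 (soliton resolution at every point).** Let $x\in\mathbb R^N$. Then $(w_x,\partial_sw_x)(s)$ is bounded in $\mathcal H$, we have $\int(\partial_sw_x)^2\rho\to0$, and the energy decreases to a limit $\Theta(x)>0$.

Every sequence $s_n\to\infty$ has a subsequence along which, for some $J\ge1$, $Q^j\in\mathcal Q$ and $L_n^j\in G$,
$$\Big\|v_x(s_n)-\sum_{j=1}^JQ^j\circ (L_n^j)^{-1}\Big\|_{H^1(\mathbb H)}\to0,\qquad \operatorname{dist}(L_n^jo,L_n^ko)\to\infty\quad(j\ne k).$$
Moreover $\Theta(x)=\sum_jI(Q^j)$ and $\operatorname{dist}(o,L_n^jo)=o(s_n)$.

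**Theorem 2 (partial regularity).**

1. The surface $\Gamma$ contains no null segment: $|T(x)-T(x')|<|x-x'|$ whenever $x\ne x'$.
2. The set $\Sigma$ is closed and $\dim_H\Sigma\le N-1$. In particular, $\dim_H\mathcal S\le N-1$.

Thus, on an open dense set of full measure, $T$ is $C^1$, $|\nabla T|<1$, and $w_x(s)\to\pm\kappa(\nabla T(x))$ exponentially.

**Theorem 3 (energy gap).** There is $\varepsilon_1=\varepsilon_1(N,p)>0$ such that $\Theta=E_0$ on $\mathcal R_0$ and $\Theta\ge E_0+\varepsilon_1$ on $\Sigma$.

The bound $N-1$ is optimal. Take a one-dimensional solution with a characteristic point [12], regard it as a function of $(t,x_1)$, and cut off its data far away. By finite speed of propagation, $\mathcal S$ contains an open piece of a hyperplane.

I do not claim that the profiles in Theorem 1 are independent of the subsequence. Section 9 proves a further refinement and records its conflict with one assertion of [16]. Theorems 1–3 do not depend on that section.

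### The method

Li and Zhao [8], following Tao [17] and related work of Feireisl [6], study bounded solutions of the damped Klein–Gordon equation on $\mathbb R^d$. Their idea is that such a solution is asymptotically compact up to finitely many translations, and that the damping forces every profile to be an equilibrium.

Equation (1.1) has no damping. However, in hyperbolic coordinates inside a backward light cone (cf. [18]) it becomes
$$v_{\tau\tau}+2\alpha v_\tau-\Delta_{\mathbb H}v+mv=f(v),$$
which is damped exactly when $p$ is subconformal. Lorentz transformations take the place of translations. We carry out the Li–Zhao scheme on the flat time slices, using time averages instead of Duhamel estimates.

For Theorem 2 we compare the decompositions at nearby vertices. This is dimension reduction in the tradition of Federer, Almgren and White. The new difficulty is that solitons can have unbounded boosts and so be invisible to ordinary rescaling. We therefore cover $\Gamma$ by boxes that are round in the rest frame of a soliton, and we show that a second soliton, however distant, costs one dimension.

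## 2. Preliminaries

For a vertex $X=(t_X,x_X)$ with $0<t_X\le T(x_X)$, let
$$K(X)=\{(t,x):t\ge0,\ |x-x_X|\le t_X-t\}\subset D\cup\Gamma .$$
Define $w_X$, $v_X$ and the energy $E_X(s)$ as above, with $(T(x),x)$ replaced by $X$. When a point $x$ is given, $X$ always denotes $(T(x),x)$, and likewise for $x'$, $x_n$, and so on.

Call $X$ *admissible* if $K(X)\setminus\{X\}\subset D$. Every vertex in $D$ is admissible. Since $T$ is 1-Lipschitz, so is every non-characteristic point of $\Gamma$.

In $D$, the pair $(u,u_t)$ is locally continuous in time with values in $H^1\times L^2$. Hence $(w_X,\partial_sw_X)(s)\in H^1\times L^2(\mathbb B)$ depends continuously on the admissible vertex $X$ and on $s\ge-\log t_X$.

### Quoted results

**(F1)** (Antonini–Merle [2]; see also [9].) For admissible $X$,
$$E_X(s_1)-E_X(s_2)=2\alpha\int_{s_1}^{s_2}\!\!\int_{\mathbb B}(\partial_sw_X)^2\frac{\rho}{1-|y|^2}.$$

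**(F2)** ([15, Corollary 3.2].) If $x\in\mathcal R$, then $\|(w_x,\partial_sw_x)(s)\|_{\mathcal H}$ is bounded below by a positive constant.

**(F3)** ([15, Theorem 1].) There are $\varepsilon_0,K_0,\mu_0>0$, depending only on $N$ and $p$, with the following property. Let $w$ solve (1.2) with $(w,w_s)\in C([s_0,\infty),\mathcal H)$. Suppose that for some sign and some $|d|<1$,
$$\varepsilon:=\|(w,w_s)(s_0)-(\pm\kappa(d),0)\|_{\mathcal H}\le\varepsilon_0 .$$
Then either $(w,w_s)\to0$ in $\mathcal H$, or there is $|d_\infty|<1$ with $|d_\infty-d|\le K_0\varepsilon$ and
$$\|(w,w_s)(s)-(\pm\kappa(d_\infty),0)\|_{\mathcal H}\le K_0\varepsilon e^{-\mu_0(s-s_0)}\qquad(s\ge s_0).$$

**(F4)** ([10]; used only in Section 9.) If $x\in\mathcal R$, then $w_x(s)$ is bounded in the unweighted space $H^1(\mathbb B)$ as $s\to\infty$.

### The hyperbolic formulation

By construction,
$$v_X(s,\xi)=\sigma^au(X-\sigma\xi),\qquad \sigma=e^{-s}/\xi^0.\tag{2.1}$$
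In the coordinate $y$ we have $dV=z^{-N-1}dy$ and $|\nabla_{\mathbb H}w|^2=z^2(|\nabla w|^2-(y\cdot\nabla w)^2)$. Also $(-\Delta_{\mathbb H}+m)z^a=a(a+1)z^{a+2}$. For $v=z^aw$, integration by parts gives
$$\|v\|^2:=\int_{\mathbb H}\big(|\nabla_{\mathbb H} v|^2+mv^2\big)dV=\|(w,0)\|_{\mathcal H}^2 .$$
This holds first for compactly supported $w$. It extends to $w\in H^1(\mathbb B)$, because cutting off a smooth function at distance $\epsilon$ from $\partial\mathbb B$ costs $O(\epsilon^\alpha)$ in the squared norm.

Write $\|\cdot\|_q$ for the $L^q(\mathbb H)$ norm. Since $-\Delta_{\mathbb H}\ge(N-1)^2/4$, we have
$$\|v\|\ge\alpha\|v\|_2.\tag{2.2}$$
So $\|\cdot\|$ is an equivalent norm on $H^1(\mathbb H)$, with inner product $\langle\cdot,\cdot\rangle$. It controls $\|v\|_r$ for $2\le r<2^*$, where $2^*=\frac{2N}{N-2}$ (and $2^*=\infty$ if $N=2$). Note that $p+1<2^*$.

Put
$$P=\|v\|_{p+1}^{p+1}=\int_{\mathbb B}|w|^{p+1}\rho,\qquad F=\|v\|^2+\|zv_s\|_2^2,\qquad I(v)=\tfrac12\|v\|^2-\tfrac1{p+1}P.$$
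Then $F=\|(w,w_s)\|_{\mathcal H}^2$, and by (F1)
$$E=\frac F2-\frac P{p+1},\qquad E'=-2\alpha\|v_s\|_2^2.\tag{2.3}$$
The norms $\|\cdot\|$ and $\|\cdot\|_q$ are $G$-invariant.

Multiply (1.2) by $\psi\rho$, where $\psi\in C_c^\infty(\mathbb B)$, and put $\varphi=z^a\psi$. This gives
$$\frac d{ds}\int_{\mathbb H}z^2v_s\varphi=-\langle v,\varphi\rangle+\int_{\mathbb H}f(v)\varphi+b(v_s,\varphi),\tag{2.4}$$
where
$$b(v_s,\varphi)=\int_{\mathbb B}w_s\Big(2y\cdot\nabla\psi+(2N-2a-1)\psi-\frac{4\alpha|y|^2}{1-|y|^2}\psi\Big)\rho .$$
We have $(1-|y|^2)|\nabla\psi|^2\le|\nabla\psi|^2-(y\cdot\nabla\psi)^2$. With (2.2), this yields
$$|b(v_s,\varphi)|\le C\|v_s\|_2\|\varphi\|.$$
Thus (2.4) extends to all $\varphi\in H^1(\mathbb H)$. Locally in time, $v\in C(H^1)$ and $v_s\in L^2L^2$. Mollifying in time, we may therefore test with $v$ itself:
$$\frac d{ds}\int_{\mathbb H}z^2v_sv=\|zv_s\|_2^2-\|v\|^2+P+b(v_s,v).\tag{2.5}$$

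Finally, let $\sigma_X(t,x)^2=(t_X-t)^2-|x-x_X|^2$. For $t=t_X-e^{-s}$, a change of variables gives
$$P_X(s)=(t_X-t)\int_{|x-x_X|<t_X-t}|u(t,x)|^{p+1}\sigma_X^{2\alpha}\,dx.\tag{2.6}$$

## 3. Stationary solutions

By subcritical elliptic regularity, each $Q\in\mathcal Q$ is $C^2$ and tends to $0$ at infinity. It satisfies $\|Q\|^2=\|Q\|_{p+1}^{p+1}$. Hence $\|Q\|\ge c>0$ and
$$I(Q)=c_p\|Q\|^2\ge\theta_0>0,\qquad c_p=\tfrac{p-1}{2(p+1)} .$$

Let $\mu(v,\xi)=\|v\|_{L^2(B(\xi,1))}$, where $B(\xi,1)$ is a geodesic ball. Integrating the Sobolev inequality on $B(\xi,1)$ over $\xi$ gives
$$\|v\|_{p+1}^{p+1}\le C\|v\|^2\sup_\xi\|v\|^{p-1}_{L^{p+1}(B(\xi,1))}.$$
By interpolation we obtain P.-L. Lions' inequality: for some $\gamma\in(0,1)$,
$$\|v\|_{p+1}\le C\|v\|^{1-\gamma}\sup_\xi\mu(v,\xi)^\gamma.\tag{3.1}$$

The next lemma is standard; see [3].

**Lemma 3.1.** Let $v_n$ be bounded in $H^1(\mathbb H)$, with $I'(v_n)\to0$ in $H^{-1}$. Along a subsequence there are $J\ge0$, $Q^j\in\mathcal Q$ and $L_n^j\in G$, with mutually diverging centres $L_n^jo$, such that
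$$v_n\circ L_n^j\rightharpoonup Q^j,\qquad r_n:=v_n-\sum_{j=1}^JQ^j\circ(L_n^j)^{-1}\to0\ \text{ in }H^1,\qquad I(v_n)\to\sum_jI(Q^j).$$
If $v_n\circ L_n\rightharpoonup Q\neq0$ for some $L_n\in G$, we may take $L_n^1=L_n$.

*Proof.* Suppose that $J$ nonzero weak limits with mutually diverging centres have been found. By Rellich's theorem they lie in $\mathcal Q$. Also $r_n\circ L_n^j\rightharpoonup0$, and
$$\|v_n\|^2=\sum_j\|Q^j\|^2+\|r_n\|^2+o(1).$$
If $\|r_n\|_{p+1}\not\to0$, then (3.1) gives $L_n^{J+1}$ such that $r_n\circ L_n^{J+1}$ has a nonzero weak limit along a subsequence. The new centres diverge from the previous ones. So this is also the weak limit of $v_n\circ L_n^{J+1}$.

Since $\|Q^j\|\ge c$, the process stops. At that stage
$$\|r_n\|^2=\langle v_n,r_n\rangle+o(1)=\int f(v_n)r_n+o(1)\to0 .$$
The energies add because the centres diverge. ∎

**Lemma 3.2.** Given $M$, there are $c_0>0$ and $R\ge1$ such that every $Q\in\mathcal Q$ with $\|Q\|\le M$ has the following properties.

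1. $\sup_\xi\mu(Q,\xi)\ge3c_0$.
2. If $\mu(Q,o)\ge c_0$, then $\mu(Q,\zeta)\ge2c_0$ for some $\zeta$ with $\operatorname{dist}(o,\zeta)\le R$.

*Proof.* Part 1 follows from (3.1). Suppose part 2 fails for solutions $Q_n$ with $R=n$. A weak limit $Q$ solves (1.3) and satisfies $\|Q\|\le M$, $\mu(Q,o)\ge c_0$ and $\sup_\xi\mu(Q,\xi)\le2c_0$. This contradicts part 1. ∎

Each solution $Q$ of (1.3) defines a self-similar solution of the wave equation on the cone $\mathcal C=\{t<-|x|\}$, namely $U_Q(-\sigma\xi)=\sigma^{-a}Q(\xi)$. Its translation symmetries form the linear space
$$V(Q)=\{h\in\mathbb R^{1+N}:\partial_hU_Q=0\text{ on }\mathcal C\}.$$
The ODE profiles correspond to $Q(\xi)=\pm\kappa_0|g(\xi,\zeta)|^{-a}$ with $\zeta=(1,d)/\sqrt{1-|d|^2}$. This family is $G$-invariant. For these profiles $V(Q)=\zeta^\perp$, where orthogonality refers to $g$.

**Lemma 3.3.** Let $Q\in\mathcal Q$. Every nonzero $h\in V(Q)$ is spacelike. If $\dim V(Q)\ge N$, then $Q$ is an ODE profile.

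*Proof.* Suppose that $0\ne h\in V(Q)$ and $g(h,h)\le0$. We may take $h$ past-directed. For $Z\in\mathcal C$ and $\lambda\ge0$ we have $Z+\lambda h\in\mathcal C$, and
$$-g(Z+\lambda h,Z+\lambda h)\ge2\lambda|g(Z,h)|\to\infty\quad(\lambda\to\infty).$$
Since $Q$ is bounded, $U_Q(Z)=U_Q(Z+\lambda h)\to0$. So $Q=0$, a contradiction.

If $\dim V(Q)\ge N$, then $V(Q)$ is a spacelike hyperplane. After a Lorentz transformation, $U_Q$ depends only on $t$. By homogeneity $U_Q=c|t|^{-a}$, and the equation forces $c=\pm\kappa_0$. ∎

## 4. Boundedness and asymptotic compactness

**Lemma 4.1.** If $X$ is admissible, then $E_X\ge0$. If in addition $E_X(s_0)\le E^*$ and $\delta>0$, then
$$F_X(s)\le C(E^*,\delta)\qquad\text{for all }s\ge s_0+\delta .$$

*Proof.* If $X\in D$, then $P_X(s)\to0$ by (2.6). So $E_X\ge0$ by monotonicity. For admissible $X\in\Gamma$, approximate $X$ by $X-(\epsilon,0)$. It follows that
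$$\int_{s_0}^\infty\|v_s\|_2^2\le E^*/(2\alpha).$$

By (2.3) and (2.5),
$$\frac{p-1}2F\le(p+1)E^*+\frac d{ds}\int z^2v_sv+C\|v_s\|_2F^{1/2}.$$
Fix $s\ge s_0+\delta$. Multiply by $\chi^2$, where $\chi=1$ on $[s,s+1]$ and $\operatorname{supp}\chi\subset[s-\delta,s+2]$. Integrating by parts gives $\int\chi^2F\le C+C(\int\chi^2F)^{1/2}$. Since $P\le\frac{p+1}2F$, we obtain
$$\int_s^{s+1}(F+P)\le C.$$

We now apply an interpolation from [9] on all of $\mathbb H$. Let $q=\frac{p+3}2\in(2,p+1)$ and $Y=\|v\|_q^q$. Then
$$Y\le CF+P,\qquad |Y'|\le q\|v_s\|_2P^{1/2}.$$
Hence $Y(s)\le\int_s^{s+1}(Y+|Y'|)\le C$.

The condition $p<\frac{N+3}{N-1}$ gives $p<5$ and $p+1<\frac{2(p+3)}{5-p}<2^*$. Choose $r$ with $\frac{2(p+3)}{5-p}<r<2^*$, and put $\lambda=\frac{p-1}{2r-p-3}$. Then $p+1=(1-\lambda)q+\lambda r$ and $\lambda r<2$. By the Hölder and Sobolev inequalities,
$$P\le Y^{1-\lambda}\|v\|_r^{\lambda r}\le CF^{\lambda r/2}.$$
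Thus $F\le2E^*+CF^{\lambda r/2}$, which bounds $F$. ∎

**Lemma 4.2.** Let $X_n$ be admissible and $v_n(s)=v_{X_n}(s_n+s)$. Suppose that the corresponding quantities $F_n$ are uniformly bounded on $[0,1]$, and that $\int_0^1\|\partial_sv_n\|_2^2\to0$. Then
$$\|z\partial_sv_n(0)\|_2\to0,\qquad I'(v_n(0))\to0\ \text{ in }H^{-1},\qquad F_n(0)-P_n(0)\to0 .$$

*Proof.* Uniformly on $[0,1]$, we have $v_n(s)-v_n(0)\to0$ in $L^2$, and hence in $L^{p+1}$ by interpolation. So $P_n$ and $E_n$ have oscillation $o(1)$ on $[0,1]$. By (2.3), so does $F_n$.

Take $0\le\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. Averaging (2.5) against $\chi$ gives $F_n(0)=P_n(0)+o(1)$.

Let $\bar v_n=\int\chi v_n\,ds$. Averaging (2.4) gives, uniformly in $\varphi$,
$$\langle\bar v_n,\varphi\rangle=\int f(v_n(0))\varphi+o(1)\|\varphi\|.\tag{4.1}$$
Take $\varphi=\bar v_n$ and $\varphi=v_n(0)$. Both $\|\bar v_n\|^2$ and $\langle\bar v_n,v_n(0)\rangle$ then equal $P_n(0)+o(1)$. Consequently
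$$\|z\partial_sv_n(0)\|_2^2+\|v_n(0)-\bar v_n\|^2=F_n(0)-P_n(0)+o(1)\to0 .$$
Inserting this in (4.1) gives $I'(v_n(0))\to0$. ∎

Let $X$ be admissible and put $\Theta(X)=\lim_{s\to\infty}E_X(s)$. By Lemma 4.1, Lemmas 4.2 and 3.1 apply along every sequence $s_n\to\infty$. This gives the decomposition in Theorem 1, so far with $J\ge0$. It also shows that
$$\lim_{s\to\infty}F_X=\lim_{s\to\infty}P_X=\Theta(X)/c_p,\qquad \Theta(X)\in\{0\}\cup[\theta_0,\infty).\tag{4.2}$$
As a decreasing limit of continuous functions, $\Theta$ is upper semicontinuous on the set of admissible vertices.

## 5. Every point of the surface carries a soliton

**Proposition 5.1.** Every $X\in\Gamma$ is admissible and satisfies $\Theta(X)\ge\theta_0$.

*Proof. Step 1: if $X\in\Gamma$ is admissible, then $\Theta(X)\ge\theta_0$.* For non-characteristic points this follows from (F2) and (4.2). In general we touch $\Gamma$ from below with cones, as in [14].

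Let $X=(T(x),x)$ be admissible and let $r>0$ be small. On the sphere $|x'-x|=r$ we have $T(x')+r>T(x)$. By compactness there is $\delta\in(0,1)$ with $T(x')+\delta r>T(x)$ on this sphere.

Hence $x'\mapsto T(x')+\delta|x'-x|$ attains its minimum over $|x'-x|\le r$ at an interior point $\bar x$. By the triangle inequality, $T(x')\ge T(\bar x)-\delta|x'-\bar x|$ near $\bar x$. So $\bar x\in\mathcal R$. Let $r\to0$ and use upper semicontinuity.

*Step 2.* Let $X\in\Gamma$ be arbitrary. Choose a point $Y$ of the compact set $K(X)\cap\Gamma$ with least time coordinate $t_Y>0$. Since $K(Y)\subset K(X)$, the point $Y$ is admissible. So $\Theta(Y)\ge\theta_0$, and it remains to prove that $Y=X$.

Suppose instead that $t_Y<t_X$. Apply Lemma 4.1 to the vertices $X-(\epsilon,0)\in D$, whose energies at $t=0$ are uniformly bounded. By (2.6) and Fatou's lemma,
$$(t_X-t)\int_{|x-x_X|<t_X-t}|u|^{p+1}\sigma_X^{2\alpha}\,dx\le C\qquad\text{for }t_Y/2\le t<t_Y .$$
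For $Z\in K(Y)$, both $X-Y$ and $Y-Z$ are future-directed causal vectors or zero. Hence $\sigma_Y(Z)\le\sigma_X(Z)$. By (2.6) at $Y$,
$$P_Y\big(-\log(t_Y-t)\big)\le C\,\frac{t_Y-t}{t_X-t}\to0\qquad\text{as }t\uparrow t_Y .$$
By (4.2), $\Theta(Y)=0$, a contradiction. ∎

This proves part 1 of Theorem 2. It also proves Theorem 1, apart from the bound $o(s_n)$, which comes from Lemma 6.3.

## 6. Comparing nearby vertices

Call a compact set $A\subset\mathbb R^N$ *uniform* if $E_x(s)\to\Theta(x)$ uniformly for $x\in A$. Every single point is uniform.

Fix a uniform set $A$ and let $s_A=1+\max_A(-\log T)$. By Lemma 4.1 there is $M$ such that $F_x(s)\le M^2$ for $x\in A$ and $s\ge s_A$. Fix $c_0$ and $R$ from Lemma 3.2 for this $M$.

A *frame* is a pair $(\tau,\xi)\in\mathbb R\times\mathbb H$. It represents the proper length scale $e^{-\tau}$ in the rest frame of its *centre* $\xi$. In view of (2.1), we define its *time* as
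$$s(\tau,\xi)=\tau-\log\xi^0 .$$
The function $\log\xi^0=\log\cosh\operatorname{dist}(o,\xi)$ is 1-Lipschitz on $\mathbb H$. A frame with time $s$ is *active for* $x\in A$ if $s\ge s_A$ and $\mu(v_x(s),\xi)\ge c_0$.

The Euclidean norm in the rest frame of $\xi$ is given by $|h|_\xi^2=g(h,h)+2g(h,\xi)^2$. It satisfies
$$|h|_o=|h|,\qquad |Lh|_{L\xi}=|h|_\xi\quad(L\in G),\qquad |h|_\eta\le e^{\operatorname{dist}(\xi,\eta)}|h|_\xi.\tag{6.1}$$
The last inequality holds because a boost of rapidity $r$ has operator norm $e^r$.

**Lemma 6.1 (two vertices give a symmetry).** Let $x_n\in A$, and let $(\tau_n,\xi_n)$ be frames with times $s_n\to\infty$. Choose $L_n\in G$ with $L_no=\xi_n$, and pass to a subsequence with $v_{x_n}(s_n)\circ L_n\rightharpoonup Q$.

1. We have $Q\in\mathcal Q\cup\{0\}$ and $\|Q\|\le M$. If the frames are active for $x_n$, then $\mu(Q,o)\ge c_0$.
2. Suppose that $x_n'\in A$ and $h_n:=e^{\tau_n}L_n^{-1}(X_n'-X_n)\to h$. Then $h\in V(Q)$. Moreover $v_{x_n'}(s_n')\circ L_n\to Q$ in $L^2_{\rm loc}$ whenever $s_n'-s_n$ is bounded.

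*Proof.* By uniformity and (2.3), for each fixed $B$,
$$\sup_{x\in A}\int_{s_n-B}^{s_n+B}\|\partial_sv_x\|_2^2\to0 .$$
Part 1 follows from Lemma 4.2 and Rellich's theorem. The Cauchy–Schwarz inequality in $s$ also gives
$$\sup_{x\in A}\Big\|\sup_{|s-s_n|\le B}|v_x(s)-v_x(s_n)|\Big\|_2\to0.\tag{6.2}$$

Put $u_n(Z)=e^{-a\tau_n}u(X_n+e^{-\tau_n}L_nZ)$. By (2.1),
$$u_n(-e^{-\tau}\zeta)=e^{a\tau}v_{x_n}(s,L_n\zeta),\qquad s=\tau+\tau_n-\log(L_n\zeta)^0 .$$
Here $|s-s_n|\le|\tau|+\operatorname{dist}(o,\zeta)$. So (6.2) gives $u_n\to U_Q$ in $L^2_{\rm loc}(\mathcal C)$.

Let $Q'$ be any subsequential weak limit of $v_{x_n'}(s_n)\circ L_n$. The same argument gives $u_n(h_n+\cdot)\to U_{Q'}$ in $L^2_{\rm loc}(\mathcal C)$ along that subsequence. Therefore
$$U_Q(Z)=U_{Q'}(Z-h)\qquad\text{on }\mathcal C\cap(h+\mathcal C).$$
For $Z\in\mathcal C$ and small $\epsilon>0$, the point $Z/\epsilon$ lies in this intersection. By homogeneity, $U_Q(Z)=U_{Q'}(Z-\epsilon h)$. Letting $\epsilon\to0$ gives $Q'=Q$. Differentiating in $\epsilon$ then gives $\partial_hU_Q=0$. The last assertion follows from $Q'=Q$ and (6.2). ∎

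**Lemma 6.2 (moving an active frame).** For each $\Lambda>0$ there is $S(\Lambda)\ge s_A$ with the following property. Let $(\tau,\xi)$ be active for $x\in A$, with time at least $S(\Lambda)$. Let $x'\in A$ and $\tau'$ satisfy
$$|X'-X|_\xi\le e^{-\tau},\qquad|\tau'-\tau|\le\Lambda .$$
Then some frame $(\tau',\eta)$ with $\operatorname{dist}(\xi,\eta)\le R$ is active for $x'$.

It is essential that $R$ does not depend on $\Lambda$.

*Proof.* Otherwise there are counterexamples with times $s_n\to\infty$. Since $|h_n|\le1$, Lemma 6.1 applies along a subsequence, and $\mu(Q,o)\ge c_0$. By Lemma 3.2, choose $\zeta$ with $\operatorname{dist}(o,\zeta)\le R$ and $\mu(Q,\zeta)\ge2c_0$.

The times $s_n'=s(\tau_n',L_n\zeta)$ satisfy $|s_n'-s_n|\le\Lambda+R$. Hence $\mu(v_{x_n'}(s_n'),L_n\zeta)\to\mu(Q,\zeta)$. So $(\tau_n',L_n\zeta)$ is active for $x_n'$ when $n$ is large, a contradiction. ∎

**Lemma 6.3 (boosts grow slowly).** If $(\tau_n,\xi_n)$ is active for $x_n\in A$ and has time $s_n\to\infty$, then $\operatorname{dist}(o,\xi_n)=o(s_n)$.

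*Proof.* Fix $\Lambda>R$. Apply Lemma 6.2 repeatedly with $x'=x_n$ and $\tau'=\tau-\Lambda$, until the time drops below $S(\Lambda)$. Each step lowers the time by at least $\Lambda-R$. So there are at most $(s_n-s_A)/(\Lambda-R)$ steps.

The final frame is active and has time in $[s_A,S(\Lambda)]$. The set $\{v_x(s):x\in A,\ s_A\le s\le S(\Lambda)\}$ is compact in $L^2(\mathbb H)$. So the final centre lies within a distance $C(\Lambda)$ of $o$. Thus
$$\operatorname{dist}(o,\xi_n)\le C(\Lambda)+\frac{R\,(s_n-s_A)}{\Lambda-R}.$$
Since $\Lambda$ is arbitrary, the lemma follows. ∎

*End of the proof of Theorem 1.* Take $A=\{x\}$ and choose $\zeta^j$ with $\mu(Q^j,\zeta^j)\ge2c_0$. For large $n$, the point $L_n^j\zeta^j$ is the centre of an active frame with time $s_n$. Apply Lemma 6.3. ∎

The next lemma recovers the regularity theorem of [14] without assuming that the point is non-characteristic.

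**Lemma 6.4.** Suppose that for some $s$, some $|d|<1$ and some sign,
$$\|(w_{x_0},\partial_sw_{x_0})(s)-(\pm\kappa(d),0)\|_{\mathcal H}<\varepsilon_0 .$$
Then a neighbourhood of $x_0$ lies in $\mathcal R_0$. On it, $T$ is $C^1$, $|\nabla T|<1$, and $w_x\to\pm\kappa(\nabla T(x))$ exponentially.

*Proof.* By continuity, the hypothesis holds on a closed ball $A$ around $x_0$. Proposition 5.1 excludes convergence to zero in (F3). So $(w_x,\partial_sw_x)\to(\pm\kappa(d(x)),0)$ exponentially and uniformly on $A$. In particular, $A$ is uniform. Applying (F3) at later and later times shows that $d(\cdot)$ is continuous.

Let $x$ be an interior point of $A$, and let $x_n'\to x$ with $x_n'\ne x$. Apply Lemma 6.1 with $x_n=x$, $L_n=\mathrm{Id}$ and $e^{-\tau_n}=|X_n'-X|$. Every limit point of $(X_n'-X)/|X_n'-X|$ lies in $(1,d(x))^\perp$. This says that $T$ is differentiable at $x$, with $\nabla T(x)=d(x)$. Since $|d(x)|<1$, the point $x$ is non-characteristic. ∎

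In particular, $\Sigma$ is closed.

## 7. The dimension of $\Sigma$

**Lemma 7.1 (flatness).** Let $A\subset\Sigma$ be uniform and let $\theta>0$. There is $S_\theta$ with the following property. If $(\tau,\xi)$ is active for $x\in A$ and has time at least $S_\theta$, then the set
$$\{X':x'\in A,\ |X'-X|_\xi\le e^{-\tau}\}$$
lies within $|\cdot|_\xi$-distance $\theta e^{-\tau}$ of an affine subspace through $X$ of dimension at most $N-1$.

*Proof.* Suppose there are counterexamples $x_n$, $(\tau_n,\xi_n)$ with times $s_n\to\infty$. Let $L_n$ and $Q\ne0$ be as in Lemma 6.1. Passing to a subsequence, we shall find a subspace $W$ with $\dim W\le N-1$ that contains every limit point $h$ of every sequence
$$h_n=e^{\tau_n}L_n^{-1}(X_n'-X_n),\qquad x_n'\in A,\quad|h_n|\le1 .$$
Then $X_n+L_nW$ has the required property for large $n$, which is a contradiction.

By Lemma 6.1, every such $h$ lies in $V(Q)$. If $\dim V(Q)\le N-1$, take $W=V(Q)$. Otherwise, by Lemma 3.3, $Q$ is an ODE profile and $V(Q)=\zeta^\perp$ for some $\zeta\in\mathbb H$. We treat this case in three steps.

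*Step 1: there is a second soliton.* Decompose $v_{x_n}(s_n)$ by Lemmas 4.2 and 3.1, with $L_n^1=L_n$. If $J=1$, then Lemma 6.4 gives $x_n\in\mathcal R_0$ for large $n$, contrary to $A\subset\Sigma$. So $J\ge2$.

Apply Lemma 3.2(1) to $Q^2$. It gives frames active for $x_n$, with time $s_n$ and centres $\hat\eta_n$, such that
$$d_n:=\operatorname{dist}(\xi_n,\hat\eta_n)\to\infty .$$
By Lemma 6.3, $d_n=o(s_n)$.

*Step 2: move it to the scale of the first.* The $\tau$-coordinate of this second frame differs from $\tau_n$ by at most $d_n$. Apply Lemma 6.2 with $x'=x_n$ and $\Lambda=2R$, at most $d_n/(2R)+1$ times, to bring that coordinate to $\tau_n$. Each step changes the time by at most $3R$. So all times are $s_n+o(s_n)$, and the lemma remains applicable.

We obtain frames $(\tau_n,\eta_n)$, active for $x_n$, with $\operatorname{dist}(\hat\eta_n,\eta_n)\le d_n/2+R$. Hence
$$\operatorname{dist}(\xi_n,\eta_n)\to\infty,\qquad\operatorname{dist}(\xi_n,\eta_n)=o(s_n).$$
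Write $L_n^{-1}\eta_n=\gamma_n(1,\omega_n)$. Then $\gamma_n\to\infty$, and along a subsequence $(1,\omega_n)$ converges to a null vector $\ell$. Put
$$W=\zeta^\perp\cap\ell^\perp .$$
Since $\zeta$ is timelike and $\ell$ is null, $\dim W=N-1$.

*Step 3: every limit point $h$ satisfies $g(h,\ell)=0$.* Suppose that $h_n\to h$ along a subsequence and $g(h,\ell)\ne0$. Put $H_n=X_n'-X_n$ and $\beta_0=e^{\tau_n}|H_n|_{\eta_n}$. Then
$$\beta_0^2=g(h_n,h_n)+2\gamma_n^2\big(g(h,\ell)+o(1)\big)^2\to\infty .$$
By (6.1), $\log\beta_0\le\operatorname{dist}(\xi_n,\eta_n)=o(s_n)$.

We now follow the second soliton to larger scales. Starting from $\eta_{n,0}=\eta_n$, Lemma 6.2 gives frames $(\tau_n-2Rk,\eta_{n,k})$, active for $x_n$, with consecutive centres at distance at most $R$. Put
$$\beta_k=e^{\tau_n-2Rk}|H_n|_{\eta_{n,k}} .$$
By (6.1), $e^{-3R}\le\beta_{k+1}/\beta_k\le e^{-R}$. Stop at the first index $k_n$ with $\beta_{k_n}\le1$. Then
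$$k_n\to\infty,\qquad k_n\le1+R^{-1}\log\beta_0=o(s_n),\qquad e^{-3R}\le\beta_{k_n}\le1 .$$
In particular, all the times are $s_n+o(s_n)$, so each step was permitted.

Choose $\tilde L_n\in G$ with $\tilde L_no=\eta_{n,k_n}$, and set $\tilde h_n=e^{\tau_n-2Rk_n}\tilde L_n^{-1}H_n$. Then
$$e^{-3R}\le|\tilde h_n|\le1,\qquad g(\tilde h_n,\tilde h_n)=e^{-4Rk_n}g(h_n,h_n)\to0 .$$
So a subsequence of $\tilde h_n$ converges to a nonzero null vector. Apply Lemma 6.1 to these final active frames. It shows that this null vector lies in $V(\tilde Q)$ for some $\tilde Q\in\mathcal Q$, contradicting Lemma 3.3. ∎

**Lemma 7.2.** Every uniform set $A\subset\Sigma$ has $\dim_HA\le N-1$.

*Proof.* Let $\hat A=\{X:x\in A\}$. Fix $\theta>0$ with $4\theta e^{2R}<1$, and define $\Lambda>R$ by $e^{-\Lambda}=4\theta e^R$. By a *box* we mean a set
$$\{Z:|Z-X|_\xi\le e^{-\tau}\},$$
where $(\tau,\xi)$ is active for $x\in A$ and has time at least $\max(S_\theta,S(\Lambda))$. By (6.1), its Euclidean diameter is at most $2e^{-\tau+\operatorname{dist}(o,\xi)}$.

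By Theorem 1 and Lemma 3.2(1), each $x\in A$ has active frames with arbitrarily large times. So finitely many boxes cover the compact set $\hat A$.

Consider one box. In its intersection with $\hat A$, choose a maximal set of points $X_i$ that are $4\theta e^{-\tau}$-separated for $|\cdot|_\xi$. Their projections onto the subspace of Lemma 7.1 are $2\theta e^{-\tau}$-separated. So there are at most $C_N\theta^{1-N}$ of them.

Lemma 6.2 gives frames $(\tau+\Lambda,\xi_i)$, active for $x_i$, with $\operatorname{dist}(\xi,\xi_i)\le R$. Their times exceed that of $(\tau,\xi)$, so they define boxes. By (6.1), the $i$-th new box contains $\{Z:|Z-X_i|_\xi\le4\theta e^{-\tau}\}$. Hence the new boxes cover the part of $\hat A$ in the old box. The diameter bound has been multiplied by at most $e^{R-\Lambda}=4\theta e^{2R}$.

After $k$ iterations, $\hat A$ is covered by at most $C(C_N\theta^{1-N})^k$ sets of diameter at most $C(4\theta e^{2R})^k$, with $C$ independent of $k$. Therefore
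$$\dim_HA\le\frac{\log C_N+(N-1)\log(1/\theta)}{\log(1/\theta)-\log(4e^{2R})}.$$
Since $R$ does not depend on $\theta$, we may let $\theta\to0$. ∎

*End of the proof of Theorem 2.* Suppose that $\dim_H\Sigma>\beta>N-1$. By Frostman's lemma, a compact subset of $\Sigma$ carries a probability measure $\nu$ with $\nu(B(x,r))\le Cr^\beta$.

The functions $x\mapsto E_x(s)$ are continuous and decrease to $\Theta$. By Egorov's theorem and inner regularity, there is a uniform set $A\subset\Sigma$ with $\nu(A)>0$. Then $\dim_HA\ge\beta$, contradicting Lemma 7.2. The remaining assertions follow from Lemma 6.4. ∎

## 8. Proof of Theorem 3

We first show that the elements of $\mathcal Q$ with least energy are exactly the ODE profiles. The use of translations to produce unstable directions is modelled on Colding–Minicozzi [5].

Take a normalized minimizing sequence for the quotient $\|v\|^2/\|v\|_{p+1}^2$ and recentre it using (3.1). It has a nonzero weak limit, which is a minimizer by the Brezis–Lieb lemma. A multiple of this minimizer lies in $\mathcal Q$. On $\mathcal Q$ the quotient is a strictly increasing function of $I$. So least-energy elements exist, and each such $Q$ minimizes the quotient. Consequently the form
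$$\mathfrak q(\psi)=\|\psi\|^2-p\int|Q|^{p-1}\psi^2$$
is nonnegative on the hyperplane $\int f(Q)\psi=0$.

For $h\in\mathbb R^{1+N}$, write $(\partial_hU_Q)(-\sigma\xi)=\sigma^{-a-1}\psi_h(\xi)$. Differentiate the wave equation and use $(a+1)(a+2-N)=m+2\alpha+1$. This gives
$$(-\Delta_{\mathbb H}+m+2\alpha+1)\psi_h=p|Q|^{p-1}\psi_h.\tag{8.1}$$
Let $r=\operatorname{dist}(o,\xi)$. By (6.1), $|\psi_h|\le Ce^r(|Q|+|\nabla Q|)$. So $e^{-r}\psi_h\in L^2$.

We improve this by an Agmon estimate. Let $\chi_k=\min(1,e^{k-r})$, so that $\chi_k\psi_h\in L^2$ and $|\nabla\chi_k|\le\chi_k$. Test (8.1) with $\chi_k^2\psi_h$, using a cutoff at infinity which is then removed. Since $p|Q|^{p-1}\le\alpha$ outside a compact set, we obtain
$$\|\chi_k\psi_h\|^2+(2\alpha+1)\|\chi_k\psi_h\|_2^2=\int\big(|\nabla\chi_k|^2+p|Q|^{p-1}\chi_k^2\big)\psi_h^2\le(1+\alpha)\|\chi_k\psi_h\|_2^2+C,$$
with $C$ independent of $k$. Hence $\psi_h\in H^1$, and (8.1) gives $\mathfrak q(\psi_h)=-(2\alpha+1)\|\psi_h\|_2^2$.

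So $\mathfrak q$ is negative definite on the range of $h\mapsto\psi_h$. That range therefore has dimension at most one. Thus $\dim V(Q)\ge N$, and $Q$ is an ODE profile by Lemma 3.3. In particular, $\min_{\mathcal Q}I=E_0$.

If $Q_n\in\mathcal Q$ and $I(Q_n)\to E_0$, then Lemma 3.1 yields exactly one profile, and it is an ODE profile. So there is $\varepsilon_1\in(0,E_0)$ such that every $Q\in\mathcal Q$ with $I(Q)<E_0+\varepsilon_1$ lies within $\varepsilon_0/2$ of an ODE profile.

If $\Theta(x)<E_0+\varepsilon_1$, then $J=1$ in Theorem 1, and Lemma 6.4 gives $x\in\mathcal R_0$. Conversely, $\Theta=E_0$ on $\mathcal R_0$ by definition. ∎

## 9. A refinement, and a discrepancy with the literature

**Proposition 9.1.** $\dim_H(\mathcal R\setminus\mathcal R_0)\le N-2$.

*Proof.* We first show that any $Q\in\mathcal Q$ with $\dim V(Q)\ge N-1$ is an ODE profile. The space $V(Q)$ is spacelike. So, after a Lorentz transformation, $w=z^{-a}Q$ depends only on $y_1$.

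Integrating $\rho$ over the other variables gives $c(1-y_1^2)^a$, which is the weight for $N=1$. So $w$ is a finite-energy stationary solution of the one-dimensional problem. Explicitly, $\phi(r)=(\cosh r)^{-a}w(\tanh r)$ is a nonzero $H^1(\mathbb R)$ solution of $\phi''-a^2\phi+f(\phi)=0$. Hence $\phi=\pm\kappa_0\cosh^{-a}(r-r_0)$, and $w$ is an ODE profile, as in [11].

By (F4), $\mathcal R\setminus\mathcal R_0$ is covered by the closed sets
$$\Sigma_k=\{x\in\Sigma:\|w_x(s)\|_{H^1(\mathbb B)}\le k\ \text{ for all }s\ge k-\log T(x)\},\qquad k\in\mathbb N.$$
Let $A\subset\Sigma_k$ be uniform. In the proof of Lemma 7.1, the sequence $v_{x_n}(s_n)$ is now precompact in $L^{p+1}(\mathbb H)$, by Rellich's theorem on $\mathbb B$. So $J=1$, and by Step 1 of that proof $Q$ is not an ODE profile. Thus $\dim V(Q)\le N-2$.

Lemma 7.1 therefore holds for $A$ with $N-2$ in place of $N-1$. The covering and Frostman arguments then give $\dim_H\Sigma_k\le N-2$. ∎

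**Remark.** The planar solution of [16] is odd across the lines $x_1=\pm x_2$, so these lines lie in $\Sigma$. Theorem 1 of [16], as stated in the arXiv version, asserts that their points near the origin, other than the origin itself, are non-characteristic. This is incompatible with Proposition 9.1, by which those points are characteristic outside a set of dimension zero.

The conflict can be checked without the covering argument. Since $\Theta$ is upper semicontinuous, its restriction to any segment of such a line has a point of continuity $x$. Then $E_{x_n'}(s_n)-\Theta(x_n')\to0$ whenever $x_n'\to x$ along the line and $s_n\to\infty$. This is all the uniformity that Lemma 6.1 needs. So every limit of $w_x(s_n)$ has a translation symmetry. By the first part of the proof above, it is zero or an ODE profile, and oddness leaves only zero. If $x\in\mathcal R$, then (F4) gives $P_x\to0$, which contradicts (F2) and (4.2).

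I have not identified the step in [16] responsible for the discrepancy. No result of [16] is used here. Theorems 1–3 are consistent with its statements, and the four-soliton behaviour at the origin is not in question.
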